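\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bt}{\mathbf t}
\newcommand{\ba}{\mathbf a}
\newcommand{\bD}{\mathbf D}
\newcommand{\bI}{\mathbf I}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
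\title{A spatial multiplicative coalescent\\ below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a random graph on a Poisson process of intensity $n$ on the $d$-dimensional torus, in which edges arrive in continuous time according to a kernel of range $n^{-1/(3\alpha)}$ attracted to the $\alpha$-stable law. We prove that for all $0<\alpha\le2$ and $d<3\alpha$, after a deterministic shift of time, the components in the critical window converge jointly at all finite sets of times. The limit is an eternal Markov coalescent of random measures that depends only on $d$ and $\alpha$. This constructs the near-critical continuum limit of spread-out percolation in the whole range below the upper critical dimension, where the number of renormalisations is unbounded as $d$ approaches $3\alpha$. The proof encodes the dynamics by a Potts field whose colours are integrated against a signed measure, and controls a truncated renormalisation flow by percolation inequalities.
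\end{abstract}

\section{Introduction}

Let edges arrive independently at rate $1/n$ between all pairs of $n$ vertices. Aldous \cite{Al} showed that the component sizes at time $1+tn^{-1/3}$, divided by $n^{2/3}$, converge to the standard \emph{multiplicative coalescent} (MC), a Markov process indexed by $t\in\mathbb R$. Aldous and Limic \cite{AL} found all the eternal versions of the MC. Limic \cite{Li} encoded their trajectories by breadth-first walks, and Corujo and Limic \cite{CL} gave an encoding of the finite dynamics that also records spanning and surplus edges.

These encodings work because two components merge at a rate determined by their sizes. When the vertices live in space, the rate depends on how the components overlap. Above the upper critical dimension the overlap is expected to average out, so that the MC reappears. This paper constructs the process that replaces it below that dimension.

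Fix $d\ge1$ and $\alpha\in(0,2]$ with $d<3\alpha$, and let $\T=(\mathbb R/\mathbb Z)^d$. An even probability density $J$ on $\mathbb R^d$ is \emph{admissible} if $\hat J$ is smooth away from $0$ and there is $\upsilon>0$ such that, for all multi-indices $\gamma$ and all $M$,
\begin{equation}\label{adm}
|\partial^\gamma(1-\hat J(k)-|k|^\alpha)|\le C_\gamma|k|^{\alpha+\upsilon-|\gamma|}\quad(|k|\le1),\qquad
|\partial^\gamma\hat J(k)|\le C_{\gamma,M}|k|^{-M}\quad(|k|\ge1).
\end{equation}
After a dilation, this includes smooth radial densities of compact support for $\alpha=2$, and multiples of $(1+|x|^2)^{-(d+\alpha)/2}$ for $\alpha<2$. Put
\[
\theta=n^{-1/3},\qquad \eps=\theta^{1/\alpha},
\]
and let $J_\eps$ be the periodisation of $\eps^{-d}J(\cdot/\eps)$. The vertices form a Poisson process of intensity $n$ on $\T$. The edge $xy$ arrives at rate $J_\eps(x-y)/n$, independently of the others. The range $\eps$ is chosen so that a path of $n^{1/3}$ steps travels a distance of order one.

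To a component $\cC$ we attach the measure $\mu_\cC=n^{-2/3}\sum_{x\in\cC}\delta_x$, with mass $|\mu_\cC|$. Given a shift $b$, let
\[
\bX_n(t)=\{\mu_\cC:\ \cC\text{ is a component at time }1+\theta(b+t)\}.
\]
This is an element of the Polish space $\mathbb M$ of countable multisets of nonzero finite measures on $\T$ with $\sum|\mu|^2<\infty$. The distance on $\mathbb M$ is $\inf(\sum_i\|\mu_i-\mu_i'\|^2)^{1/2}$, where $\|\cdot\|$ is the bounded Lipschitz norm and the infimum is over enumerations padded with zeros.

\begin{theorem}[Scaling limit]\label{main}
There is an $\mathbb M$-valued process $(\bX(t),t\in\mathbb R)$, with law depending only on $d$ and $\alpha$, such that the following holds. For every admissible $J$ there are shifts $b=b(n,J)$, with $\theta b\to0$, for which the finite-dimensional distributions of $\bX_n$ converge to those of $\bX$.
\end{theorem}

In particular, the ordered component sizes divided by $n^{2/3}$ converge in $l^2$. To describe the dynamics of the limit, let $\Gamma_\delta$ be the heat kernel of $\T$ at time $\delta$. For $t<t'$, link each pair $\mu,\mu'$ in $\bX(t)$ independently with probability
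\[
1-\exp\Big(-(t'-t)\iint\Gamma_\delta(x-y)\,\mu(dx)\,\mu'(dy)\Big),
\]
and add up the measures in each connected class. Call the result $\bY^\delta$. With $\Gamma_\delta$ replaced by $1$, this is the transition rule of the MC.

\begin{theorem}[Dynamics of the limit]\label{dyn}
Let $t<t'$.
\begin{enumerate}[label=(\alph*),nosep]
\item Almost surely, $\bX(t')$ consists of the sums over the classes of a partition of $\bX(t)$.
\item As $\delta\to0$, $\bY^\delta$ converges in law to $\bX(t')$, jointly with the values of $\bX$ at any finite set of times not exceeding $t$. The process $\bX$ is Markov.
\item As $T\to\infty$, uniformly in $k\in2\pi\mathbb Z^d$ with $|k|^\alpha\le T$,
\[
\E\sum_{\mu\in\bX(-T)}|\hat\mu(k)|^2\sim\frac1{T+|k|^\alpha},\qquad
\E\sum_{\mu\in\bX(-T)}|\mu|^3\sim T^{-3}.
\]
\end{enumerate}
\end{theorem}

Part (c) shows that the limit is not empty, that it changes with $t$, and that its components are not uniformly spread over $\T$. Both theorems are proved in Section \ref{S:proofs}.

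\begin{remark}[The shift]
The shift is a finite sum of explicit integrals, defined in Lemma \ref{flow}. It compensates for short cycles. By power counting, the term with $L$ loops has order $\eps^{L(3\alpha-d)-\alpha}$, with a logarithm when the exponent vanishes. Thus $\lfloor\alpha/(3\alpha-d)\rfloor$ orders must be subtracted. This number is positive once $d\ge2\alpha$, and it is unbounded as $\alpha\downarrow d/3$.
\end{remark}

\begin{example}[Finite range]
For $\alpha=2$ the theorems cover $d\le5$, with range $n^{-1/6}$. The one-loop term of $b$ is $\frac12\sum_kG(k)^2+O(1)$, with $G$ as in \eqref{G}. It has order $\log n$ for $d=4$ and $n^{1/6}$ for $d=5$.
\end{example}

The closest earlier results concern epidemics with $\alpha=2$. Lalley \cite{La} for $d=1$, and Lalley and Zheng \cite{LZ} for $d=2,3$, showed that the exploration from a set of seeds converges to super-Brownian motion killed at the rate of its own local time; see also \cite{LPZ}. For $d\ge4$ there is no local time. Hong \cite{Ho} obtained a limit there on a shorter time scale, on which the interaction reduces to a constant drift. Konarovskyi and Limic \cite{KL} constructed interacting coalescents from finitely many weakly linked blocks. Mean-field limits on tori are proved in \cite{BN} in high dimensions and in \cite{CMS} for a range of long-range models. We have not found in the literature a limit that keeps the interaction when $d\ge2\alpha$.

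The proof combines several known ideas. The description of percolation by a cubic Potts field with one colour is classical in physics \cite{PL}. Our integration over colours is the measure of Harman and Snowden \cite{HS} for the infinite symmetric group at parameter $1$; see also \cite{BR}. The flow and its order-by-order bounds follow Polchinski \cite{Po} and Keller, Kopper and Salmhofer \cite{KKS}. Truncating such a flow and treating the remainder separately is an idea of Duch \cite{Du} for singular stochastic equations. The continuity argument in Section \ref{S:apriori} is in the spirit of \cite{BFS}. What we add is a way to make these formal tools exact for the graph process. Expansions are used only at small scales, and their remainders are bounded by positive quantities attached to the components.

Section \ref{S:field} encodes the graph at several times by a single field. Section \ref{S:flow} shows that, under an a priori bound, the moments of this field hardly depend on $n$ and $J$. Section \ref{S:apriori} proves the a priori bound throughout the critical window. Section \ref{S:proofs} concludes, and Section \ref{S:open} lists open problems.

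\section{The coloured graph and its field}\label{S:field}

Fix once and for all $D$ with $\max(d,2\alpha)<D<3\alpha$ such that
\[
\kappa:=3\alpha-D\quad\text{satisfies}\quad 2\alpha/\kappa\notin\mathbb N,\qquad\text{and put}\quad \Phi_r=r^{-(D-\alpha)/2}.
\]
Using $D$ instead of $d$ weakens bounds at scales $r\le1$ and avoids logarithms.

We write $X\lesssim Y$ for $|X|\le CY$. We write $X\prec Y$ if $|X|\le\eps^{-\zeta}Y$ for every fixed $\zeta>0$ and all large $n$. Implicit constants may depend on degrees of polynomials and on the truncation order $N$ introduced below. Exponents, as in $\eps^{-C}$, never depend on $N$. Convolution operators are identified with their kernels and with their Fourier multipliers.

\subsection{Nested graphs and correlation inequalities}

Let $\bt_1\ge\dots\ge\bt_m$ be even signed measures on $\T$, nonnegative away from $0$. Let $\|\bt\|$ be their largest total variation. Consider nested graphs $\cG_1\supset\dots\supset\cG_m$ on the Poisson vertices, with independent pairs, in which $xy$ is an edge of $\cG_l$ with probability $1-e^{-W_l(x-y)/n}$, where
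\[
W_l=(1+\theta b+\theta\bt_l)J_\eps .
\]
The graphs in Theorem \ref{main} correspond to $\bt_l=t_l\delta_0$. We always have $\theta(|b|+\|\bt\|)\le\eps^c$ for some $c>0$.

Unless stated otherwise, sums run over the components of $\cG_1$. The two-point measure $\tau$ is defined by $\hat\tau(k)=\E\sum_\cC|\hat\mu_\cC(k)|^2$, and $\chi=\hat\tau(0)$. Put $\Sigma_r=\sum_{|k|\le1/r}\hat\tau(k)$. Both $\tau$ and $\hat\tau$ are nonnegative. Comparison with band-limited functions and covering by balls therefore give
\begin{equation}\label{Sigma}
\Sigma_r\asymp\E\sum_\cC\big(r^{-d}\mu_\cC(B(0,r))\big)^2,\qquad \Sigma_r\lesssim\Sigma_{2r}.
\end{equation}
Our a priori bound, with $A\ge1$, is
\[
\mathbf H(A,R):\qquad \Sigma_r\le A^2\Phi_r^2\quad\text{for all }r\in[\eps,R].
\]

We use the Mecke formula and two facts from \cite{HHLM}, whose proofs apply on the torus. The first is the BK inequality: the probability that increasing events occur on disjoint sets of Poisson points is at most the product of their probabilities. The second is that, given the component of a vertex, the other vertices form a Poisson process of smaller intensity with unchanged edge probabilities. As in \cite{AN}, these yield, for $f\ge0$ and integers $p_i,p\ge2$,
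\begin{equation}\label{tree}
\E\sum_{\cC_i\text{ distinct}}\prod_i\mu_{\cC_i}(f)^{p_i}\le\prod_i\E\sum_\cC\mu_\cC(f)^{p_i},\qquad
\E\sum_\cC|\mu_\cC|^p\le C^pp!\,\chi^{2p-3}.
\end{equation}
The next lemma is a crude version of Hutchcroft's tightness theorem \cite{Hu}.

\begin{lemma}\label{max}
Let $f\ge0$ be bounded and $S=\sum_\cC\mu_\cC(f)^2$.
\begin{enumerate}[label=(\roman*),nosep]
\item If $y\ge\theta^2\|f\|_\infty$ and $\mathbb P(\max_\cC\mu_\cC(f)\ge y)\le\frac12$, then $\max_\cC\mu_\cC(f)\le y\log^5n$ outside an event of probability smaller than any power of $1/n$.
\item $\E S^p\prec(\E S+\theta^4\|f\|_\infty^2)^p$ for every $p$. This bound remains valid for the left side computed with one or two vertices added at fixed positions.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside an event as in (i), all degrees are at most $\log^2n$. Take a rooted spanning tree of a component with $\mu_\cC(f)>y\log^5n$, and repeatedly cut off a minimal subtree of weight at least $y$. Each piece weighs at most $(1+\log^2n)y$, so we obtain $\log^2n$ disjoint pieces. By BK this has probability at most $2^{-\log^2n}$, which proves (i).

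Part (i) applies with $y^2=2\E S+\theta^4\|f\|_\infty^2$, so $\E\sum_\cC\mu_\cC(f)^{2p}\prec y^{2p}$. Now expand $S^p$ and use \eqref{tree}. Added vertices merge $O(\log^2n)$ components, which costs only a logarithmic factor.
\end{proof}

\subsection{Integration over colours}

Let $F(a)$, $a\in\mathbb N$, be constant outside a finite set, with generic value $F(*)$. Define
\[
\int F(a)\,da=F(*)+\sum_a\big(F(a)-F(*)\big).
\]
Every point has mass $1$, and so does $\mathbb N$. Suppose that $F$ depends on several variables only through the equalities among them and with finitely many fixed integers. Its iterated integral is then the value at $q=1$ of the polynomial that gives its sum over $\{1,\dots,q\}$ for large $q$. Hence Fubini's theorem holds.

A \emph{colour} is an element $a\in\mathbb N^m$, integrated coordinate by coordinate. Let $\Pi_l(a,a')$ be the indicator that the first $l$ coordinates agree, with $\Pi_0=1$. All our functions depend on colours only through these indicators, which we call their \emph{pattern}. With a bounded number of colours involved, an integral is a bounded linear combination of values of the integrand.

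As integral operators, $\Pi_l\Pi_{l'}=\Pi_{\min(l,l')}$. The operator $\bI=\Pi_m-\Pi_0$ projects onto \emph{centred} functions, meaning those with integral zero. Two consequences will be used repeatedly.
\begin{enumerate}[label=\textbf{C.\arabic*},nosep]
\item\label{C1} A centred function of one colour that involves no fixed colour is zero.
\item\label{C2} A centred kernel in two colours that involves no fixed colour is a combination of the $\Pi_l-\Pi_{l-1}$. In particular it vanishes on the diagonal.
\end{enumerate}

Give each component of each $\cG_l$ its own variable in $\mathbb N$. The colour $\sigma_x$ of a vertex lists the variables of its $m$ components. Define the spin field
\[
\omega_a=\theta^2\sum_x\bI(a,\sigma_x)\,\delta_x,
\]
and let $\av{\cdot}$ denote integration over these variables followed by expectation over the graphs. A \emph{component moment} is a quantity
\begin{equation}\label{moment}
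\mathfrak m=\E\prod_{i}\ \sum_{\cC\text{ component of }\cG_{l_i}}\ \prod_{j=1}^{p_i}\mu_\cC(f_{ij}),\qquad\text{with all }p_i\ge2.
\end{equation}

\begin{lemma}\label{moebius}
Every component moment is a linear combination, with universal coefficients, of quantities $\av{\prod_{i,j}\omega_{a_{ij}}(f_{ij})}$.
\end{lemma}

\begin{proof}
The graphs induce on vertices $x_1,\dots,x_p$ a chain $\rho$ of $m$ partitions of $\{1,\dots,p\}$. Colours $a_1,\dots,a_p$ induce a chain $\pi(a)$ through their pattern, and every chain arises in this way. The integral of $\prod_i1\{\sigma_{x_i}=a_i\}$ equals $1\{\pi(a)\text{ is coarser than }\rho\}$. By M\"obius inversion, every function $g(\rho)$ is a combination of such integrals.

Replacing $1\{\sigma_{x_i}=a_i\}$ by $\bI(a_i,\sigma_{x_i})$ turns $g(\rho)$ into $\sum_E(-1)^{|E|}g(\rho^E)$, where $\rho^E$ isolates the indices in $E$ at every level. For the function $g$ corresponding to \eqref{moment}, the terms with $E\ne\emptyset$ vanish because $p_i\ge2$.
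\end{proof}

\subsection{The field and its smoothed versions}

We write $u=(a,x)$, and use a dot for integration over $u$. A polynomial in a centred field $\phi$ is specified by symmetric kernels that are centred in each colour. Its gradient is determined by $\nabla_{(a,x)}\phi_{(a',x')}=\bI(a,a')\delta(x-x')$. For a convolution kernel $K$ we put $K:\nabla^2=\nabla\cdot K\nabla$.

A \emph{Gaussian field with covariance $K$} is a symbol $\xi$ whose moments $\mathbf E$ are defined by Wick's rule from $\bI(a,a')K(x-x')$. No positivity is required. For linear $L$ we set
\[
\mathbf E[F(\xi)e^{L(\xi)}]=e^{\mathbf E[L^2]/2}\,\mathbf E[F(\xi+\mathbf E[\xi L])].
\]
Gaussian integration by parts and the formula for the derivative in the covariance hold, since their proofs use only linearity and Fubini's theorem. From now on $\av{\cdot}$ includes $\mathbf E$.

Let $\xi$ have covariance $\theta J_\eps$, and define
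\[
\ba=\sum_{l=1}^m(1+\theta b+\theta\bt_l)^{1/2}(\Pi_l-\Pi_{l-1}),\qquad \phi=\ba J_\eps\omega+\xi,
\]
where the square root is a power series of measures. We claim that
\begin{equation}\label{HS}
\av{F(\phi)}=e^{-n}\sum_{h\ge0}\frac{n^h}{h!}\int\mathbf E\Big[F(\xi)\prod_{i=1}^he^{\theta(\ba\xi)_{u_i}}\Big]du_1\cdots du_h .
\end{equation}
Indeed, integrating over the variables of the components is the same as integrating over all vertex colours, subject to $\Pi_l(\sigma_x,\sigma_y)=1$ for every edge $xy$ of $\cG_l$. Averaging this constraint over the edges gives a factor $e^{-W_l(x-y)/n}$ for each pair whose colours first differ in coordinate $l$. For such a pair the kernel $\ba^2J_\eps$ equals $-W_l(x-y)$, and for equal colours it is zero. Since $\theta^3=1/n$, the product of these factors is the term $e^{\mathbf E[L^2]/2}$ on the right of \eqref{HS}. The shift $\mathbf E[\xi L]$ is $\ba J_\eps\omega$. This proves \eqref{HS}. Read as an expectation over graphs, each integral grows polynomially in $h$, so the series may be differentiated term by term.

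Put $U(\phi)=n\int(e^{\theta(\ba\phi)_u}-1)\,du$. Integration by parts in \eqref{HS} gives
\begin{equation}\label{bareSD}
\av{\phi F}=\theta J_\eps\av{(\nabla+\nabla U)F}.
\end{equation}
If $n$, $J$, $b$ and $F$ depend on a parameter $\lambda$, and a prime denotes $\partial_\lambda$, then
\begin{equation}\label{bareRusso}
\av{F}'=\big\langle F'+FU'+\tfrac12(\nabla+\nabla U)\cdot(\theta J_\eps)'(\nabla+\nabla U)F\big\rangle .
\end{equation}

We now smooth the field. Define
\begin{equation}\label{G}
G=\frac{\theta J_\eps}{1-(1-\theta)J_\eps},\qquad P_s=e^{-s\Delta^2},\qquad G_s=P_sG,\qquad B_s=-\partial_sG_s=\Delta^2G_s,
\end{equation}
and call $r=r(s)=(\eps^4+s)^{1/4}$ the \emph{scale} at time $s$. By \eqref{adm}, $G(k)$ is close to $(1+|k|^\alpha)^{-1}$ for $|k|\ll1/\eps$ and decays rapidly beyond $1/\eps$. A dyadic decomposition of the multipliers gives, for $s\le1$,
\begin{equation}\label{kernels}
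|\partial^\gamma B_s|\lesssim r^{\alpha-4-d-|\gamma|}(1+|x|/r)^{-d-4+\alpha},\qquad
|\partial^\gamma P_sJ_\eps|\lesssim r^{-d-|\gamma|}(1+|x|/r)^{-d-\alpha}.
\end{equation}
Let $\av{F}_s=\av{F(P_s\phi+\xi_s)}$, where $\xi_s$ is an independent Gaussian field with covariance $G_s(1-P_s)$. Then
\begin{equation}\label{gen}
\partial_s\av{F}_s=\av{\cN F}_s,\qquad \cN=\tfrac12B_s:\nabla^2-\Delta^2\phi\cdot\nabla .
\end{equation}

Fix $A$ and $R$. At time $s\le R^4$, a \emph{leg} is an expression $r^{|\gamma|}\partial^\gamma P_{s'-s}\phi_a(x)$ with $s\le s'\le R^4$ and $r=r(s')$. Its \emph{weight} is $A\Phi_r$. Let $H$ be an integral of products of legs. We write $\|H\|$ for the total variation of its coefficients, each multiplied by the weights of its legs, maximised over colour patterns.

All the Gaussian covariances between legs of scales $r$ and $r'$ are $\lesssim\Phi_{\max(r,r')}^2$. The solution of $(\partial_{s'}+\cN)H_{s'}=0$ with $H_s=H$ is obtained by smoothing the legs of $H$ and contracting some of them in pairs. Hence
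\begin{equation}\label{back}
\|H_{s'}\|\lesssim\|H\|\qquad(0\le s'\le s).
\end{equation}
The next lemma recovers from the graph the bound that positivity would give for a true expectation.

\begin{lemma}\label{holder}
Under $\mathbf H(A,R)$ we have $\av{H}_s\prec\|H\|$ for $s\le R^4$. For $s=0$ this remains true when $H$ is multiplied by one or two factors $e^{z(\ba\phi)_u}$ with $0\le z\le\theta$.
\end{lemma}

\begin{proof}
The Gaussian pairings obey the bound. It remains to treat $\av{\prod_i\omega_{a_i}(f_i)}$, where $f_i$ satisfies the second bound in \eqref{kernels} at scale $r_i$, up to convolution with a measure of bounded variation.

Expand this as a sum over tuples of vertices. The colour integral is bounded, and it vanishes if some vertex of the tuple is alone in its component of $\cG_1$. A component containing a set $E$ of at least two indices contributes at most
\[
\sum_\cC\prod_{i\in E}\mu_\cC(|f_i|)\le\prod_{i\in E}\Big(\sum_\cC\mu_\cC(|f_i|)^2\Big)^{1/2}.
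\]
By \eqref{Sigma}, Minkowski's inequality and Lemma \ref{max}(ii), every moment norm of the $i$th factor is $\prec A\Phi_{r_i}$. Here we used $\theta^2r^{-d}\le\Phi_r$ for $r\ge\eps$. H\"older's inequality concludes.

By \eqref{HS}, a factor $e^{z(\ba\phi)_{(a,x)}}$ adds a vertex at $x$ with colour $a$, whose mass and edge rates are multiplied by $z/\theta\le1$. Its component may carry a single index, but that index contributes at most the same square root.
\end{proof}

\section{The renormalisation flow}\label{S:flow}

Let $T\ge1$ and $\|\bt\|\le T$. Put $\mathsf m=\theta^{-1}-1$, so that $G=\theta J_\eps/(1-\mathsf m\theta J_\eps)$, and define
\begin{equation}\label{V0}
V^\circ=\tfrac{\mathsf m}2\,\phi\cdot\phi-U
=-\tfrac12\,\phi\cdot(b+1+\bt)\phi-\sum_{p\ge3}\frac{\theta^{p-3}}{p!}\int(\ba\phi)_u^p\,du,
\end{equation}
where $\bt=\sum_l\bt_l(\Pi_l-\Pi_{l-1})$.

To compare two models $(n,J)$ and $(\tilde n,\tilde J)$ with $n\le\tilde n\le2n$, we interpolate both $n$ and $J$ linearly in $\lambda\in[0,1]$ and keep $\bt$ fixed. The intermediate kernels are uniformly admissible.

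\subsection{The effective potential and the shift}

We look for a shift of the form $b=\sum_{2\le j<2\alpha/\kappa}b_j$. Assign order $(j,0)$ to $b_j$, and order $(0,1)$ to $\bt$ and to the constant $1$ in the quadratic term of \eqref{V0}. Assign order $(p-2,0)$ to the coefficient $\theta^{p-3}$. Orders add under multiplication.

Fix a large $N$. Expand $\ba$, and let $V_0$ be the part of $V^\circ$ with orders $(j,i)$ such that $i+j\le N$. Let $V_s$ solve Polchinski's equation up to that order:
\begin{equation}\label{pol}
\partial_sV-\tfrac12B_s:\nabla^2V+\tfrac12\nabla V\cdot B_s\nabla V=\cR,
\end{equation}
where $\cR$ collects the terms of $\frac12\nabla V\cdot B_s\nabla V$ with $i+j>N$.

Write $V^{p,j,i}$ for the kernel with $p$ legs and order $(j,i)$. It vanishes unless $i+j\ge1$ and $p\le j+2$. By \ref{C1} and \ref{C2}, no terms with $p\le1$ are produced. A kernel $V^{2,j,0}$ depends only on equality of colours, so it is $\bI$ times an even signed measure that does not depend on $m$.

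Put $\nu=\alpha-\kappa/2\in(0,2)$. For a translation invariant kernel $Q$, fix one position and maximise over colour patterns. Define $|Q|_r$ as follows.
\begin{itemize}[nosep]
\item If $i\ge1$, it is the total variation.
\item If $i=0$ and $p\ge3$, it is the total variation weighted by $(1+\operatorname{diam}/r)^\nu$, where $\operatorname{diam}$ is the diameter of the set of positions.
\item If $i=0$ and $p=2$, it is $|\int Q|+r^{-\nu}\int|x|^\nu|Q|(dx)$.
\end{itemize}
In the last case we use the identity
\begin{equation}\label{second}
Q*f=\Big(\int Q\Big)f+\tfrac12\int\big(f(\cdot+y)+f(\cdot-y)-2f\big)\,Q(dy).
\end{equation}
It shows that $Q$ acts on $B_s$, or on a leg of scale $r$, as if its total variation were $O(|Q|_r)$.

\begin{lemma}\label{flow}
The $b_j$ can be chosen, depending only on $n$ and $J$, so that $b_j\lesssim\eps^{j\kappa/2-\alpha}$ and the following holds for some $c_0>0$ and all $s\le1$:
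\[
|V_s^{p,j,i}|_r\lesssim T^ir^e,\qquad |\partial_\lambda V_s^{p,j,i}|_r\lesssim(\eps/r)^{c_0}T^ir^e,
\qquad e=(p-2)\tfrac{D-\alpha}2+j\tfrac\kappa2+(i-1)\alpha .
\]
\end{lemma}

\begin{proof}
We use induction on $i+j$ and, for a fixed order, downward induction on $p$. By \eqref{kernels}, $\|B_s\|_\infty\lesssim r^{\alpha-D-4}$, and the weighted $L^1$ norm of $B_s$ is $\lesssim r^{\alpha-4}$, because $\nu<4-\alpha$. Use the first bound for $B_s:\nabla^2V$, and the second together with \eqref{second} for $\nabla V\cdot B_s\nabla V$. This gives
\begin{equation}\label{rhs}
\partial_sV^{p,j,i}\lesssim T^ir^{e-4}
\end{equation}
in total variation, with the weight $(1+\operatorname{diam}/r)^\nu$ when $i=0$. Note that $ds=4r^3dr$.

For $p\ge3$ we have $e=(p-3)\alpha+(j-p+2)\kappa/2+i\alpha\ge0$. The initial value involves only $b_{j'}$ with $j'<j$, and it is $\lesssim T^i\eps^e$. For $p=2$ we have $e=j\kappa/2+(i-1)\alpha$. By the choice of $\kappa$, the exponent vanishes only for $(p,j,i)=(3,1,0)$ and $(2,0,1)$. The corresponding terms are
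\begin{equation}\label{marginal}
-\tfrac16\int\phi_u^3\,du\qquad\text{and}\qquad-\tfrac12\,\phi\cdot(1+\bt)\phi,
\end{equation}
and they depend on neither $s$ nor $\lambda$. The term $(2,1,0)$ is zero. Whenever $e>0$, integrating \eqref{rhs} from $0$ gives the claim.

There remain the terms $(2,j,0)$ with $2\le j<2\alpha/\kappa$. For these $e<0<e+\nu$, and the initial kernel is $-\frac12b_j\delta_0$. Integrating \eqref{rhs} from $0$ bounds $\int|x|^\nu|V^{2,j,0}|$ by $Cr^{e+\nu}$. The derivative in $s$ does not involve $b_j$, so we may \emph{define $b_j$ by requiring that $\int V_1^{2,j,0}=0$}. Integrating backwards from $s=1$ gives $\int V_s^{2,j,0}\lesssim r^e$. At $s=0$ this is the bound on $b_j$.

For the derivative in $\lambda$, take $c_0\le\min(\upsilon,\alpha)$, smaller than every nonzero $|e|$ and than $\kappa/2$. At low frequencies,
\[
1/G(k)=1+|k|^\alpha+O\big(|k|^\alpha(\eps|k|)^{c_0}\big),
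\]
with corresponding bounds on derivatives, and only the error term depends on $\lambda$. So $B_s'$ satisfies \eqref{kernels} with an extra factor $(\eps/r)^{c_0}$. The derivatives of the initial values obey the same bounds as the initial values. Differentiating \eqref{pol} and repeating the induction proves the second estimate.
\end{proof}

This fixes $b$, and $\theta b\lesssim\eps^\kappa$. For the rest of this section we assume that, for some $c>0$,
\begin{equation}\label{small}
\mathbf H(A,R)\text{ holds},\qquad \varrho:=AR^{\kappa/2}+TR^\alpha\le\eps^c .
\end{equation}
Since $p-2\le j$, Lemma \ref{flow} and \eqref{second} give, for $s\le R^4$,
\begin{gather}
\|\nabla_uV^{p,j,i}\|\lesssim r^{-\alpha}A\Phi_r\,(Ar^{\kappa/2})^j(Tr^\alpha)^i,\label{force}\\
\int\|(B_s\nabla)_v\nabla_uV\|\,dv\lesssim r^{-4}\varrho,\qquad
\|\nabla_u\cR\|\lesssim\eps^{-C}\varrho^N.\label{gain}
\end{gather}
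The last bound also holds for $\cR$, $\cR'$ and $G'_s:\nabla^2\cR$. Without using \eqref{second}, all kernels still obey their bounds in total variation up to a factor $\eps^{-C}$.

\subsection{Integration by parts at every scale}

Let $\bD=\nabla-\nabla V_s=e^V\nabla e^{-V}$, and consider the operators
\[
\cY=\phi-G_s\bD,\qquad
\cH=e^V\big(\partial_s-\tfrac12B_s:\nabla^2\big)e^{-V},\qquad
\cL=e^V\big(\partial_\lambda+\tfrac12G_s':\nabla^2\big)e^{-V}.
\]
The exponentials are only a notation: these are differential operators with polynomial coefficients. They commute with each other, as do the components $\cY_u$. This is immediate before conjugation by $e^V$, because $\partial_sG_s=-B_s$. Expanding the definitions and using \eqref{gen} and \eqref{pol}, we find
\begin{equation}\label{key}
\partial_s+\cN=\cH+\cR-(\Delta^2\cY)\cdot\nabla .
\end{equation}

\begin{proposition}[Schwinger--Dyson equations]\label{SD}
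Assume \eqref{small}. For every $M$, if $N$ is large enough, then for all $s\le R^4$ and all $H$ of bounded degree,
\[
\av{\cY H}_s=G_s\,z_s(H),\qquad\text{where}\quad\sup_u|z_s(H)_u|\lesssim\eps^M\|H\|.
\]
\end{proposition}

\begin{proof}
Since $\nabla U=\mathsf m\phi-\nabla V^\circ$, identity \eqref{bareSD} gives the formula at $s=0$ with
\[
z_0(H)=\av{H\,\nabla(V_0-V^\circ)}.
\]
Use Taylor's formula with integral remainder for the exponential in $U$, and truncate the series for $\ba$. The expansion parameters $\theta A\Phi_\eps=A\eps^{\kappa/2}$ and $\theta T$ are at most $\varrho$, and $\theta b_j\lesssim\varrho^j$. Lemma \ref{holder} therefore gives $z_0(H)\prec\eps^{-C}\varrho^N\|H\|$.

Let $H_{s'}$ be as in \eqref{back}, and put $y(s')=\av{\cY H_{s'}}_{s'}$. By \eqref{gen}, the derivative of $y$ is the average of $[\partial_{s'}+\cN,\cY]H_{s'}$. We have
\[
[\cR,\cY]=G_{s'}\nabla\cR,\qquad [\nabla_v,\cY_u]=\nabla_v\phi_u+(G_{s'}\nabla)_u\nabla_vV .
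\]
So \eqref{key} gives $\partial_{s'}y=-\Delta^2y+G_{s'}w(s')$, where
\[
w(s')_u=\av{H_{s'}\nabla_u\cR}_{s'}-\int\big\langle(\Delta^2\cY)_v\,(H_{s'}\nabla_u\nabla_vV)\big\rangle_{s'}\,dv .
\]
As $P_{s-s'}G_{s'}=G_s$, Duhamel's formula yields $y(s)=G_sz_s(H)$ with
\[
z_s(H)=z_0(H_0)+\int_0^sw(s')\,ds'.
\]
This expression is linear in $H$.

Let $Z_p$ be the supremum of $|z_s(H)_u|/\|H\|$ over $u$, over $s\le R^4$ and over $H$ of degree at most $p$. Lemma \ref{holder}, applied directly to $w$, gives $Z_p\prec\eps^{-C}$, with $C$ independent of $p$. On the other hand, we may insert $\av{\cY\,\cdot}_{s'}=G_{s'}z_{s'}(\cdot)$ into the last term of $w$. That term becomes
\[
\int z_{s'}\big(H_{s'}(B_{s'}\nabla)_v\nabla_uV\big)_v\,dv .
\]
Now \eqref{back}, \eqref{gain} and $\int_0^1r^{-4}ds\prec1$ give
\[
Z_p\prec\eps^{-C}\varrho^N+\varrho\,Z_{p+N}.
\]
Iterating $N$ times proves $Z_p\prec\eps^{-C}\varrho^N$.
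\end{proof}

\subsection{Changing the model}

\begin{proposition}\label{change}
Assume \eqref{small} for all $\lambda\in[0,1]$, with $R$ fixed along the interpolation. Let $F=\prod_{i=1}^p\phi_{a_i}(f_i)$ with $\|f_i\|_\infty\le1$. Then
\[
\partial_\lambda\av{F}_{R^4}\prec\eps^{c_0}R^{-C_p},
\]
where $C_p$ does not depend on the exponent $c$ in \eqref{small}.
\end{proposition}

\begin{proof}
Write $\approx$ for equality up to $O(\eps^M)$, where $M$ is as large as we wish once $N$ is large. Let $F_s$ solve $(\partial_s+\cN)F_s=0$ with $F_{R^4}=F$, for every $\lambda$. Then $\av{F}_{R^4}=\av{F_0}_0$.

Apply \eqref{bareRusso} to $F_0$. As in the previous proof, we may replace $V^\circ$ by $V_0$; the errors contain at most two exponentials. Then $\nabla+\nabla U$ becomes $\bD+\mathsf m\phi$, and $U'$ becomes $\frac12\mathsf m'\phi\cdot\phi-V'$. Substitute $\phi=G\bD+\cY$ and move each $\cY$ to the left. The commutators produced are colour traces, which vanish by \ref{C2}. Terms beginning with $\cY$ are $\approx0$ by Proposition \ref{SD}. Since
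\[
\mathsf m'G^2+(1+\mathsf mG)^2(\theta J_\eps)'=G',
\]
what remains is $\partial_\lambda\av{F_0}_0\approx\av{\cL F_0}_0$.

Next, \eqref{key} and the commutation relations give
\[
\partial_s\av{\cL F_s}_s=\av{[\partial_s+\cN,\cL]F_s}_s
=\av{[\cR,\cL]F_s}_s-\av{(\Delta^2\cY)\cdot[\nabla,\cL]F_s}_s .
\]
Every term in $[\cR,\cL]F_s$ contains $\cR'$, $\nabla\cR$ or $G_s':\nabla^2\cR$. The polynomial $[\nabla,\cL]F_s$ has norm at most $\eps^{-C_p}$. So the right side is $\approx0$, by Lemma \ref{holder}, \eqref{gain} and Proposition \ref{SD}. We conclude that
\[
\partial_\lambda\av{F}_{R^4}\approx\big\langle-FV'+\tfrac12\bD\cdot G'_{R^4}\bD F\big\rangle_{R^4}.
\]
Every term on the right contains $V'$ or $G'_{R^4}$. By Lemma \ref{flow} we have $\|V'\|\lesssim\eps^{c_0}R^{-C}$, and the expansion of $1/G$ in its proof gives $\|G'_{R^4}\|_\infty\lesssim\eps^{c_0}R^{-C}$. All other factors are at most $R^{-C_p}$, because $A\le R^{-\kappa/2}$ and each further order gains $\varrho$. Lemma \ref{holder} concludes.
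\end{proof}

\section{A priori bounds in the critical window}\label{S:apriori}

We first treat very negative times by a continuity argument. We then cross the window by a monotonicity argument.

\begin{proposition}\label{sub}
Fix a small $\eta>0$. Let $m=1$ and $\bt=-T\delta_0$, where $\eps^{-\eta}\le T\le\eps^{\kappa/4-\alpha}$, and define $R$ by $TR^\alpha=R^{\kappa/4}$. For large $n$, $\mathbf H(C,R)$ holds with a constant $C$. Moreover, uniformly in such $T$ and in $|k|^\alpha\le T$,
\[
\hat\tau(k)\sim\frac1{T+|k|^\alpha},\qquad\E\sum_\cC|\mu_\cC|^3\sim T^{-3}.
\]
\end{proposition}

\begin{proof}
Let $\beta=1+\theta b-\theta T$. At the largest $T$ we have $R=\eps$ and $\beta\le1-\theta T/2$. Counting paths gives $\tau\le\theta\sum_{j\ge0}\beta^jJ_\eps^{*j}$, and hence $\Sigma_\eps\lesssim\Phi_\eps^2$.

The quantity $\sup_{\eps\le r\le R}\Sigma_r/\Phi_r^2$ is continuous in $T$. For the first claim it therefore suffices to show that $\mathbf H(A,R)$ implies $\mathbf H(C,R)$, when $A=\eps^{-\zeta}$ and $\zeta$ is small in terms of $\eta$. Under this assumption \eqref{small} holds.

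Following \eqref{marginal}, write $V=\frac12(T-1)\phi\cdot\phi+\tilde V$, and put $\tilde G_s=G_s/(1+(T-1)G_s)$. Proposition \ref{SD} becomes
\begin{equation}\label{massive}
\av{\phi H}_s=\tilde G_s\av{\nabla H-H\nabla\tilde V}_s+O(\eps^M\|H\|).
\end{equation}
By \eqref{force}, $\|\nabla_u\tilde V\|\lesssim r^{-\alpha}A^2\Phi_rR^{\kappa/2}$.

For $\eps\le r\le R$, let $\hat g$ be a smooth even cutoff to the shell $|k|\asymp1/r$, or to the ball $|k|\lesssim1/R$ when $r=R$. Take $s=r^4$. A dyadic decomposition gives $\|\tilde G_sg\|_1\lesssim r^\alpha$ for a shell, and $\|\tilde G_sg\|_1\prec1/T=R^{\alpha-\kappa/4}$ for the ball. Apply \eqref{massive} to $\phi_a(g)\phi_{a'}(g)$ with $a\ne a'$. The term with $\nabla H$ is $O(\Phi_r^2)$. By Lemma \ref{holder}, the term with $\nabla\tilde V$ is $\prec A^3R^{\kappa/4}\Phi_r^2$, which is smaller. On the other hand,
\[
-\av{\phi_a(g)\phi_{a'}(g)}_s=\beta\sum_k|\hat g(k)\hat J(\eps k)P_s(k)|^2\,\hat\tau(k)+O(\Phi_r^2).
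\]
Summing over dyadic shells gives $\Sigma_r\lesssim\Phi_r^2$. For scales comparable to $\eps$, where $\hat J(\eps k)$ may be small, we use $\Sigma_r\lesssim\Sigma_{2r}$. This proves the first claim.

Now take $A=C$ and $s=R^4$, and write $\tilde G=\tilde G_s$. We have $\|\tilde G\|_1\prec1/T$ and $\|\tilde G\|_\infty\lesssim\Phi_R^2$, and each derivative costs $1/R$. By Lemma \ref{flow}, the kernels of $\tilde V$ satisfy
\begin{equation}\label{vertex}
|V^{p,j,i}|_R\lesssim T\,\Phi_R^{2-p}R^{(2j+i-1)\kappa/4},\qquad 2j+i-1\ge1 .
\end{equation}
Start from a product of $E=2$ Fourier coefficients of $\phi$ with frequencies $\pm k$, or of $E=3$ with frequency $0$, in distinct colours. Apply \eqref{massive} repeatedly to any remaining leg. Each step either joins two legs by a line $\tilde G$ or attaches a vertex of $\tilde V$. Joining two legs increases the norm by at most a constant factor. Attaching a vertex multiplies it by a factor $\prec R^{\kappa/4}$. By Lemma \ref{holder}, we may stop after a bounded number of vertices with an error $O(\eps^M)$.

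We obtain a finite sum of diagrams in which every vertex is connected to an external leg. A connected piece with just one external leg vanishes by \ref{C1}. Since $E\le3$, only connected diagrams survive. Bound the external lines and the lines of a spanning tree in $L^1$, and the other lines in $L^\infty$. Two-leg vertices are absorbed into an adjacent line by \eqref{second}. A diagram with $L$ loops has $\sum(p-2)=E-2+2L$, so \eqref{vertex} shows that its value is
\[
\prec T^{1-E}\Phi_R^{2-E}\prod_{\text{vertices}}R^{(2j+i-1)\kappa/4}.
\]

For $E=2$, the diagram without vertices is $-\tilde G(k)\sim-1/(T+|k|^\alpha)$, and the others are $o(1/T)$. The quantity being expanded is $-(1+o(1))\hat\tau(k)+o(1/T)$.

For $E=3$, note that $T^{-2}\Phi_R^{-1}R^{\kappa/4}=T^{-3}$. The diagram consisting of the cubic vertex in \eqref{marginal} equals $T^{-3}\int\prod_i\bI(a_i,\sigma)\,d\sigma=2T^{-3}$. Every other diagram gains at least one more factor $R^{\kappa/4}$. The quantity being expanded is $2\beta^{3/2}\,\E\sum_\cC|\mu_\cC|^3$.
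\end{proof}

The next lemma uses an integrated form of an inequality of Aizenman and Barsky \cite{AB}. It holds for all large $n$, whether or not $T$ depends on $n$.

\begin{lemma}\label{cross}
There is $c_1>0$ with the following property. Suppose that at time $-T$ we have $|T\chi-1|\le c_1$ and $\E\sum_\cC|\mu_\cC|^3\ge T^{-3}/2$. Then for every $\bt$ with $\|\bt\|\le c_1T$,
\begin{equation}\label{dust}
\E\sum_\cC|\mu_\cC|\min(1,T^2|\mu_\cC|)\lesssim T .
\end{equation}
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $1-e^{-h\theta^2}$. Then
\[
\mathsf M_\bt(h):=\E\sum_\cC|\mu_\cC|(1-e^{-h|\mu_\cC|})
\]
is $\theta^{-1}$ times the probability that a vertex added at $0$ is connected to a mark.

Condition on its component $\cC$ at time $-T$. A connection in $\cG_1$ requires a mark in $\cC$, or a new edge from $\cC$ to a vertex that is connected to a mark outside $\cC$. The total rate of such edges has conditional mean at most $(1+c_1)T|\mu_\cC|\mathsf M_\bt(h)$. By Jensen's inequality,
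\begin{equation}\label{ABineq}
\mathsf M_\bt(h)\le\mathsf M_{-T}\big(h+(1+c_1)T\,\mathsf M_\bt(h)\big).
\end{equation}

Let $X$ be the mass of a component at time $-T$, under the intensity measure weighted by $|\mu|^2/\chi$. Then $\E X\ge T^{-2}/4$, and $\E X^2\lesssim T^{-4}$ by \eqref{tree}. The Paley--Zygmund inequality gives $\mathbb P(X\ge T^{-2}/8)\ge2c_2$ for an absolute constant $c_2>0$. For $h\ge16T^2$ it follows that
\[
\mathsf M_{-T}(h)=h\chi\,\E\frac{1-e^{-hX}}{hX}\le(1-c_2)(1+c_1)\frac hT .
\]
Choose $c_1$ so that $(1-c_2)(1+c_1)^2<1$. Then \eqref{ABineq} gives $\mathsf M_\bt(16T^2)\lesssim T$, which is \eqref{dust}.
\end{proof}

\begin{corollary}\label{apriori}
If $\eta>0$ is small and $\|\bt\|\le\eps^{-\eta}$, then $\mathbf H(\eps^{-C\eta},1)$ holds for large $n$.
\end{corollary}

\begin{proof}
Take $T=\eps^{-\eta}/c_1$. By Proposition \ref{sub}, \eqref{dust} holds. So the largest mass is at most $CT$ with probability at least $\frac12$. Lemma \ref{max}(i) and \eqref{dust} then give $\chi_\bt\prec T^2$.

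Conditioning on a component at time $-T$, as above, gives the inequality of measures
\[
\tau_\bt\le\tau_{-T}+\tau_{-T}*J_\eps*(\bt_1+T\delta_0)*\tau_\bt .
\]
Convolve twice with the indicator of $B(0,r)$ and evaluate at $0$. A positive definite function is largest at $0$, so \eqref{Sigma} yields $\Sigma_r(\bt)\lesssim(1+T\chi_\bt)\Sigma_r(-T)$. Proposition \ref{sub} bounds the right side for $r\le R$. For larger $r$ we use $\Sigma_r\le\Sigma_R$ and $\Phi_R\le T^C$.
\end{proof}

\section{Convergence to the spatial coalescent}\label{S:proofs}

\begin{proposition}\label{rate}
Fix $m$ and the integers in \eqref{moment}. There are $c,\eta>0$ and a limit $\mathfrak m_\infty$, independent of $J$, such that
\[
\mathfrak m_{n,J}-\mathfrak m_\infty\lesssim\eps^c
\]
for large $n$, uniformly over $\|\bt\|\le\eps^{-\eta}$ and $\|f_{ij}\|_{C^1}\le\eps^{-\eta}$.
\end{proposition}

\begin{proof}
Let $p=\sum p_i$, and take $R=\eps^\gamma$ with $\gamma=c_0/(2C_p)$. If $\eta$ is much smaller than $\gamma$, Corollary \ref{apriori} gives \eqref{small} along any interpolation. By Proposition \ref{change}, $\av{\prod\phi_{a_{ij}}(f_{ij})}_{R^4}$ changes by at most $\eps^{c_0/3}$ along it.

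At time $R^4$ the field tested against $f$ is $\omega(\ba J_\eps P_{R^4}f)$ plus a Gaussian term. The function $(\ba J_\eps P_{R^4}-1)f$ is $O(R^{c'}\|f\|_{C^1})$ on centred fields, for some $c'>0$, and the Gaussian covariances are $O(R^{c'}\|f\|_{C^1}^2)$. Argue as in Lemma \ref{holder}, using $\chi\le\eps^{-C\eta}$. We may then replace the smoothed field by $\omega$, with an error at most $R^{c'}\eps^{-C'\eta}$. By Lemma \ref{moebius},
\[
\mathfrak m_{n,J}-\mathfrak m_{\tilde n,\tilde J}\lesssim\eps^c\qquad(n\le\tilde n\le2n).
\]
Summing over $n,2n,4n,\dots$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and of Theorem \ref{dyn}(c)]
We may decrease $\eta$ in Proposition \ref{rate} without changing $c$. Given a large $T$, choose $n$ so that $\eps^{-\eta}=T^{1+1/\alpha}$, with $\eta$ so small that $\eps^c=o(T^{-3})$. Comparing with Proposition \ref{sub} shows that the limiting moments have the asymptotics stated in Theorem \ref{dyn}(c).

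Hence the hypothesis of Lemma \ref{cross} holds for every fixed large $T$ and all large $n$. For bounded $\|\bt\|$ we deduce that
\begin{equation}\label{nodust}
\limsup_{n\to\infty}\E\sum_{|\mu_\cC|\le\zeta}|\mu_\cC|^2\lesssim\zeta^{1/2}\qquad\text{as }\zeta\to0 .
\end{equation}
Also $\chi$ is bounded in $n$, because it converges. These two facts imply tightness in $\mathbb M$.

Consider a subsequential limit of the joint law at finitely many times. The functionals in \eqref{moment} are continuous on $\mathbb M^m$, and they are uniformly integrable by \eqref{tree}. So the limit has the moments $\mathfrak m_\infty$.

These moments determine its law. By \eqref{tree}, each finite measure $\E\bigotimes_i\sum_{\mu\in\bX(t_{l_i})}|\mu|^2\delta_\mu$ has exponential moments in the masses, so it is determined by the $\mathfrak m_\infty$. We thus know all joint moments of the numbers of components in Borel sets of measures with mass above any $\zeta>0$. By \eqref{tree} again, the $p$th factorial moment of such a number is at most $(\chi/\zeta^2)^p$. The joint law of these numbers is therefore determined.

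The limiting laws are consistent and do not depend on $J$. Kolmogorov's extension theorem provides $\bX$. The argument applies equally to general measures $\bt_l$, with bounds that depend only on $\|\bt\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}(a) and (b)]
Let $\Gamma$ be an even probability measure. Take $\bt_1=t\delta_0+(t'-t)\Gamma$, and let the lower levels be the time $t$ and any finitely many earlier times. Let $\bY_n$ be the components of $\cG_1$. Let $\bY_{n,\zeta}$ be those obtained after deleting the time-$t$ components of mass at most $\zeta$. Matching each component with its largest remaining piece shows that
\begin{equation}\label{dist}
\operatorname{dist}(\bY_n,\bY_{n,\zeta})^2\le\sum_{\mu\in\bY_n}|\mu|^2-\sum_{\mu\in\bY_{n,\zeta}}|\mu|^2 .
\end{equation}
A pair of vertices counted on the right is joined by a self-avoiding path that meets a deleted component $\cC$. The parts of the path before its first visit and after its last visit to $\cC$ are disjoint. Condition on $\cC$ and use BK. The expectation of the right side of \eqref{dist} is then at most
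\[
\big(1+(t'-t)\chi_{\bt}\big)^2\ \E\sum_{\mu\in\bX_n(t),\,|\mu|\le\zeta}|\mu|^2 .
\]
By \eqref{nodust}, this tends to $0$ as $n\to\infty$ and then $\zeta\to0$.

First take $\Gamma=\delta_0$, so that $\bY_n=\bX_n(t')$. Along a subsequence, the partitions induced on the largest time-$t$ components converge jointly with $(\bX_n(t),\bX_n(t'))$. By the preceding bound, the deleted components contribute no mass in the limit. This proves (a).

Now take $\Gamma=\Gamma_\delta$. Given the graph up to time $t$, distinct components are linked independently, with probability
\[
1-\exp\Big(-(t'-t)\iint(J_\eps*\Gamma_\delta)(x-y)\,\mu_\cC(dx)\,\mu_{\cC'}(dy)\Big).
\]
As $J_\eps*\Gamma_\delta\to\Gamma_\delta$ uniformly, $\bY_{n,\zeta}$ converges, for all but countably many $\zeta$, to the analogous truncation of $\bY^\delta$. By monotone convergence and the analogue of \eqref{dist}, these truncations converge in $\mathbb M$ to $\bY^\delta$ as $\zeta\to0$. Hence $\bY_n$ converges to $\bY^\delta$, jointly with the earlier times.

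For fixed $n$, each component moment with $\Gamma=\Gamma_\delta$ converges, as $\delta\to0$, to the one with $\Gamma=\delta_0$. Proposition \ref{rate} is uniform in $\delta$, so the same is true of the limiting moments. The bounds used for tightness and for determining the law are also uniform in $\delta$. This proves the convergence in (b).

Finally, let $F$ be bounded and continuous on $\mathbb M$. We have just shown that $\E[F(\bY^\delta)\mid\bX(t)]$ converges weakly in $L^2$ to $\E[F(\bX(t'))\mid\bX(s),s\le t]$. The functions of $\bX(t)$ form a weakly closed subspace of $L^2$, so the limit is a function of $\bX(t)$. This is the Markov property.
\end{proof}

\section{Related results and open problems}\label{S:open}

Our limit is taken on a fixed torus while the number of vertices within range of a point diverges. It describes the crossover away from mean-field behaviour. It does not give the critical exponents of a fixed kernel in infinite volume; for those, see Hutchcroft \cite{Hu2}. It would be natural to let the side of the torus grow in $\bX$ and to study the resulting phase transition.

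We have proved convergence of finite-dimensional distributions, for Poisson vertices and smooth kernels. Convergence in the Skorokhod topology and the corresponding theorem for lattice models are not proved here.

The process $\bX$ records where the components lie, but not their spanning trees or surplus edges. In the mean-field case these are described by the constructions of \cite{CL}. For $d<2\alpha$ we expect each component to have finitely many surplus edges in the limit, giving a spatial augmented coalescent. For $d\ge2\alpha$ we expect infinitely many short cycles, so that the surplus itself needs renormalisation. Is there a limit for the dynamical spanning forest, and through it for the minimal spanning tree, in the whole range $d<3\alpha$?

\end{document}
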